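\documentclass[9pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}
\newcommand{\on}{\operatorname}
\newcommand{\bC}{\mathbb C}\newcommand{\bQ}{\mathbb Q}\newcommand{\bL}{\mathbb L}\newcommand{\bG}{\mathbb G}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cS}{\mathcal S}\newcommand{\cW}{\mathcal W}
\newcommand{\fF}{\mathfrak F}\newcommand{\fo}{\mathfrak o}\newcommand{\bI}{\mathbf I}
\newcommand{\Gv}{\check G}\newcommand{\git}{/\!\!/}
\newcommand{\Bun}{\on{Bun}}\newcommand{\Shv}{\on{Shv}}\newcommand{\Nilp}{\on{Nilp}}\newcommand{\Rep}{\on{Rep}}
\newcommand{\Hom}{\on{Hom}}\newcommand{\End}{\on{End}}\newcommand{\Whit}{\on{Whit}}\newcommand{\Ran}{\on{Ran}}
\newcommand{\coeff}{\on{coeff}}\newcommand{\Poinc}{\on{Poinc}}\newcommand{\MCG}{\on{MCG}}\newcommand{\gr}{\on{gr}}
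\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{pr}[subsubsection]{Proposition}
\newtheorem{lm}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{df}[subsubsection]{Definition}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{conj}{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title{Quantum Betti geometric Langlands at generic level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the quantum Betti geometric Langlands conjecture for every simple group $G$ of adjoint type and transcendental $q$, on curves of genus at least two (at least three for $\on{PGL}_2$). Whittaker coefficients identify twisted sheaves on $\Bun_G$ with nilpotent singular support with the factorization homology of $\Rep_q(\check G)$. The main step is a rigidity theorem for skein categories, proved by specializing to roots of unity.
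\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

\subsubsection{} A cusp form is determined by its Fourier coefficients, and a converse theorem says which collections of coefficients occur. The geometric counterpart of the first statement is the non-vanishing of Whittaker coefficients of automorphic sheaves. It is due to F\ae rgeman--Raskin at the critical level (\cite{FR}) and to Bogdanova at rational levels (\cite{B1}). In this paper we prove a converse theorem at generic level: the only constraints on the Whittaker coefficients of a nilpotent sheaf are topological.

\subsection{Quantum Betti geometric Langlands theory.}

\subsubsection{} Let $X$ be a smooth projective connected complex curve of genus $g$, and $G$ a simple group. A level $c$ determines a twisting on $\Bun_G$ and a parameter $q$ for the quantum group of $\Gv$. Let $\Shv_{c,\Nilp}(\Bun_G)$ be the category of all twisted Betti sheaves with singular support in the global nilpotent cone. Bogdanova (\cite{B2}) has assembled the Whittaker coefficients into a functor
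$$\bL_X:\Shv_{c,\Nilp}(\Bun_G)\to\int_X\Rep_q(\Gv)$$
with values in factorization homology.

\begin{conj}[\cite{BZN}, \cite{B2}]\label{conj}
The functor $\bL_X$ is an equivalence.
\end{conj}

\subsubsection{} At the critical level the corresponding statement, with the usual renormalization, is proved in \cite{GLC}. For twistings of finite order, Park has constructed the spectral action (\cite{Park}). At irrational levels, the \emph{de Rham} quantum Langlands equivalence is established in \cite{OAI}. The Betti statement does not follow in the way it does at the critical level. There the two settings are compared through the spectral action and Hecke eigensheaves, and at an irrational level there are no non-trivial Hecke operators.

\subsection{Main result.}

\begin{thm}\label{main}
Let $G$ be simple of adjoint type. Let $g\geq2$, and $g\geq 3$ if $G=\on{PGL}_2$. If $q$ is transcendental, then $\bL_X$ is an equivalence. After a shift, it is t-exact for the perverse t-structure.
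\end{thm}

The hypothesis on $q$ means that $e^{\pi ic}$ is transcendental. It excludes only countably many levels. All connected components of $\Bun_G$ are included.

\begin{cor}\label{corintro}
Under the same hypotheses:
\begin{enumerate}[(a)]
\item $\Shv_{c,\Nilp}(\Bun_G)$ depends only on the oriented surface underlying $X$.
\item The endomorphism algebra of the first Whittaker coefficient, as a functor on nilpotent perverse sheaves, is the $\Gv$-skein algebra of $X$.
\item Nilpotent twisted perverse sheaves are modules over a finitely generated Noetherian algebra.
\end{enumerate}
\end{cor}

Part (a) is the quantum form of the topological invariance conjectured in \cite{BZN}. For the untwisted problem see \cite{NY2} and \cite{FK}.

\begin{rem}
We do not treat algebraic values of $q$, low genus, or non-adjoint $G$. We use two recent preprints: \cite{B2} for the existence of $\bL_X$, and \cite{OAI} for the full faithfulness of de Rham Whittaker coefficients. The statements we need are Theorems \ref{bog} and \ref{oai}.
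\end{rem}

\subsubsection{} Write $\cS=\int_X\Rep_q(\Gv)$. Its heart $\cS^\heartsuit$ is the category of modules over the skein category of $X$. It has compact projective generators $P_\lambda$, indexed by dominant weights of $\Gv$. Put $d=(2g-2)\dim G$. We deduce Theorem \ref{main} from the following statement, which involves no sheaves on $\Bun_G$.

\begin{thm}\label{rigidity}
Let $G,g,q$ be as above. Let $\cC\subset\cS^\heartsuit$ be a full subcategory closed under colimits, whose inclusion has a left adjoint $L$. Assume that:
\begin{enumerate}[(i)]
\item $\cC$ is equivalent to the category of modules over a finitely generated algebra;
\item $\cC$ is stable under a subgroup of finite index in the mapping class group;
\item for every $\lambda\neq0$ the image of $\End(P_\lambda)$ in $\End(LP_\lambda)$ has Gelfand--Kirillov dimension at least $d$.
\end{enumerate}
Then $\cC=\cS^\heartsuit$.
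\end{thm}

\subsection{Outline of the argument.}

\subsubsection{} In Section \ref{micro} we write each Whittaker coefficient as a microstalk of a Hecke transform with Iwahori level. This reduces its study to the theorem of Nadler--Taylor (\cite{NT}), whose twisted form is in \cite{B1}. The passage to Iwahori level is the familiar one from Whittaker to Iwahori--Whittaker sheaves, compare \cite[Section 3]{B1}. It shows that $\bL_X$ is t-exact and behaves well in families.

\subsubsection{} In Section \ref{image} we show that $\bL_X$ is fully faithful, by transporting an identity of regular holonomic kernels from \cite{OAI}. We then check (i)--(iii) for its essential image. Property (i) comes from constructibility, (ii) from moving the curve, and (iii) from degenerating to the critical level.

\subsubsection{} Sections \ref{roots} and \ref{end} prove Theorem \ref{rigidity}. By (iii), the category $\cC$ is obtained from the skein category by adjoining fractions. By (i), finitely many fractions suffice. We specialize $q$ to a root of unity of large order, where the skein category becomes finite over the character variety (\cite{GJS}). The poles of our fractions then form a divisor, which by (ii) is invariant under the mapping class group. There is no such divisor, so the fractions have no poles. The use of supports at roots of unity is a multiplicative analog of the $p$-support of a D-module, studied by Kontsevich and Bitoun.

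\subsection{Notations and conventions.}

\subsubsection{Lie theory.} From now on $G,g,q$ are as in Theorem \ref{main}. Thus $\Gv$ is simply connected. Let $N\subset G$ be a maximal unipotent subgroup and $\check\rho$ the half-sum of positive coroots. Dominant coweights $\lambda$ of $G$ index the simple objects $V_\lambda$ of $\Rep_q(\Gv)$. We fix a root $t$ of $q$ over which the braiding is defined.

\subsubsection{Sheaves.} The twisting at level $c$ is the power $(c-h^\vee)/2h^\vee$ of the determinant line bundle $\cL$. Sheaves are complexes of sheaves in the analytic topology, with no finiteness condition on stalks. Nilpotent sheaves are weakly constructible, for a fixed stratification of each chart. On such sheaves the six operations commute with limits and colimits. Microstalks are t-exact and detect singular support (\cite{KS}).

\subsubsection{Character varieties.}\label{charvar} Let $\mu:\Gv^{2g}\to\Gv$ be the product of commutators and $Y=\mu^{-1}(1)$. Let $Y^{\on{good}}$ be the locus of irreducible representations with central stabilizer. Under our hypothesis on $g$, the scheme $Y$ is an integral normal complete intersection of codimension $\dim G$, and $Y\setminus Y^{\on{good}}$ has codimension at least two (\cite{Li}, \cite[Theorem II.6]{Fal}). The locus $Y^{\on{good}}$ is a principal $\Gv_{\on{ad}}$-bundle over a smooth open subset $M\subset Y\git\Gv$ of dimension $d$.

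\section{Generalities.}

\subsection{Coefficient functors.}

\subsubsection{}\label{cutoff} There is a quasi-compact open $U\subset\Bun_G$ such that restriction to $U$ is an equivalence on twisted sheaves. Indeed, each sufficiently unstable Harder--Narasimhan stratum is smoothly covered by a stack of Levi bundles whose central $\bG_m$ acts non-trivially on $\cL$. Since $c$ is irrational, such a stack carries no twisted sheaves. See \cite[Section 2.2]{OAI}; the argument there applies to Betti sheaves without change.

\subsubsection{} For a divisor $D=\sum\lambda_ix_i$ with dominant coefficients, let $\cN_D=\Bun_N^{\check\rho(\omega)(-D)}$. It has a map $p_D$ to $\Bun_G$ and the Whittaker function $\psi_D$. The Betti Whittaker coefficient is
$$\coeff_D(\cF)=R\Gamma_{\on{Re}\psi_D\geq0}(\cN_D,p_D^!\cF)[-\dim\cN_D].$$
When $X$ and the distinct points $x_i$ vary over a base, the same formula gives a sheaf on the base. It is twisted by a power of a line bundle there.

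These functors are the restrictions to strata of a single functor $\coeff^{\on{loc}}$ with values in the Whittaker category $\Whit_{\Ran}$. In the Betti setting the latter is defined by the Kirillov model (\cite{G2}, \cite[Section 2.1]{B2}).

\subsection{The skein category.}

\subsubsection{} The category $\cS$ is the category of modules over a connective DG category. Its objects $\cP_V$ are obtained by inserting a finite-dimensional $V\in\Rep_q(\Gv)$ at a framed point. So $\cS$ has a left and right complete t-structure, and the objects $P_V=H^0(\cP_V)$ are compact projective generators of the heart. We put $\cP_\lambda=\cP_{V_\lambda}$ and $P_\lambda=P_{V_\lambda}$. The algebra $\End(P_0)$ is the skein algebra (\cite{Co}).

\subsubsection{} We recall the description of $\cS^\heartsuit$ from \cite{BBJ1}, \cite{BBJ2}. Let $X^\circ$ be the complement of a disc in $X$. There is an algebra $\cA$ in $\Rep_q(\Gv)$, equal to $\cO_q(\Gv)^{\otimes2g}$ with product twisted by $R$-matrices. It receives the quantum moment map $\mu_q:\fF\to\cA$ from the reflection equation algebra. The Rosso homomorphism $\fF\to U_q(\check{\mathfrak g})$ makes every object of $\Rep_q(\Gv)$ an $\fF$-module. Then $\cS^\heartsuit$ is the category of equivariant $\cA$-modules on which the two actions of $\fF$ agree, and
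$$P_V=\cA\otimes_{\fF}V,\qquad \Hom(P_V,\mathsf N)=\Hom_{U_q}(V,\mathsf N).$$
This category is a product of \emph{blocks}, indexed by the cosets of the root lattice of $\Gv$. The mapping class group $\MCG$ of $X^\circ$ acts on $\cA$ by equivariant automorphisms fixing $\mu_q$. Hence it acts on $\cS^\heartsuit$, and semilinearly on each $P_V$.

\subsection{The Langlands functor.}

The fundamental local equivalence $\on{FLE}$ identifies Whittaker sheaves with lax sections of the constructible cosheaf $\Rep_q(\Gv)$ on the Ran space. At irrational level it goes back to \cite{G1}. It is local on the curve and sends the standard object indexed by $\lambda$ to $V_\lambda$.

\begin{thm}[{\cite{B2}}]\label{bog}
There is a fully faithful functor $\Gamma_q$ from $\cS$ to lax sections of $\Rep_q(\Gv)$, defined topologically, and a functor $\bL_X$ with
$$\Gamma_q\circ\bL_X\cong\on{FLE}\circ\coeff^{\on{loc}}.$$
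\end{thm}

Restricting to one point $x$, we get
\begin{equation}\label{onepoint}
\Hom(\cP_\lambda,\bL_X\cF)\cong\coeff_{\lambda x}(\cF),
\end{equation}
up to a shift independent of $\lambda$. This is compatible with monodromy in $x$, up to scalars which depend on the trivializations. In particular $\bL_X$ commutes with limits and colimits.

\section{Whittaker coefficients as microstalks.}\label{micro}

\subsection{Statement.}
Consider a family of curves with disjoint sections $x_i$, over a real analytic manifold $T$, possibly with boundary. We allow coefficients in any commutative ring over which the twisting is defined.

\begin{df}
A weakly constructible twisted sheaf $\cF$ on the relative $\Bun_G$ is \emph{admissible} if:
\begin{itemize}
\item its singular support maps into the nilpotent cone of the relative cotangent bundle;
\item its pullback along any analytic arc $[0,\epsilon)\to T$ is the $*$-extension of its restriction over $(0,\epsilon)$.
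\end{itemize}
\end{df}

\begin{pr}\label{microstalk}
\begin{enumerate}[(a)]
\item If $\cF$ is admissible, then $\coeff_D(\cF)$ is a twisted local system on $T$, with stalks $\coeff_{D_\tau}(\cF_\tau)$.
\item With complex coefficients, $\coeff_{\lambda x}$ is t-exact on $\Shv_{c,\Nilp}(\Bun_G)$, up to a shift independent of $\lambda$.
\end{enumerate}
\end{pr}

\subsection{Proof of Proposition \ref{microstalk}.}

We write the proof for $D=\lambda x$. For several points one makes the same construction at each of them.

\subsubsection{A Hecke transform.} Let $z$ be a coordinate at $x$, and let $\bI$ be the conjugate by $z^{-\check\rho}$ of the Iwahori subgroup opposite to $N$. Let $\cN^\bI$ be obtained from $\cN_0$ by replacing $L^+N$ at $x$ with $LN\cap\bI$. It maps to $\Bun_G^\bI$. The Whittaker character is trivial on $LN\cap\bI$, so we get a functional $\coeff^\bI$.

The orbit $O_\lambda=\bI z^\lambda$ in the affine Grassmannian is the affine space $(LN\cap\bI)/z^\lambda L^+Nz^{-\lambda}$. Let
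$$\Bun_G\xleftarrow{\ h_1\ }\on{Hk}_\lambda\xrightarrow{\ h_2\ }\Bun_G^\bI$$
be the corresponding Hecke stack. The map $h_1$ is smooth, and $h_2$ is a fibration with fiber $O_\lambda$. The description of $O_\lambda$ gives
$\cN_{\lambda x}=\cN^\bI\times_{\Bun_G^\bI}\on{Hk}_\lambda$.
By base change,
$$\coeff_{\lambda x}\cong\coeff^\bI\circ H_\lambda,\qquad H_\lambda=h_{2*}h_1^![-\dim O_\lambda].$$
The target of $H_\lambda$ is twisted by $\cL$ and by the character of the torus of $\bI$ that the level attaches to $\lambda$.

Compactify $h_2$ using $\overline{O}_\lambda$. Then $H_\lambda(\cF)$ is a proper direct image of the twisted external product of $\cF$ with the $*$-extension of a rank one local system on $O_\lambda$. So $H_\lambda$ commutes with $*$-pullback in $T$ and with $*$-extension in $T$. Every Higgs field in the singular support of $H_\lambda(\cF)$ agrees away from $x$ with one in the singular support of $\cF$, as in \cite{NY1}. Thus $H_\lambda$ preserves admissibility.

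Now take complex coefficients. As $c$ is irrational, distinct coweights give distinct characters modulo integral ones. So no other $\bI$-orbit supports a local system with the equivariance of the one on $O_\lambda$. The extension is therefore clean, and $h_{2*}h_1^!=h_{2!}h_1^!$. Since $h_2$ is affine, Artin vanishing shows that $H_\lambda$ is t-exact up to the shift by $\dim\Bun_G^\bI-\dim\Bun_G$.

\subsubsection{The first coefficient.} The shifted conormal of $\cN^\bI$ consists of the Higgs fields $f+\sum c_jp_j$ in Kostant normal form, where $c_j\in H^0(X,\omega^{d_j}((d_j-1)x))$ and the $d_j$ are the degrees of $G$. It maps isomorphically to the parabolic Hitchin base. So it meets the nilpotent cone transversally, at one smooth point.

This is the situation of \cite{NT}; see \cite[Section 5]{B1} for the twisted form. The theorem there says that $\coeff^\bI$ is a shift of the microstalk at this point. Together with the exactness of $H_\lambda$, this proves (b).

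More precisely, it gives a chart, a point $y$ and a real function $F$ near $y$ such that $\coeff^\bI(\cF)=(R\Gamma_{F\geq0}\cF)_y$ up to shift, and the graph of $dF$ meets the nilpotent cone transversally. The function $F$ is written in coordinates linearizing the action of $\check\rho$. Hence $F$ and the isomorphism can be constructed with parameters, locally on $T$. By transversality and non-characteristic deformation, the Morse group is the relative cohomology of a compact pair which is locally independent of $\tau\in T$. It therefore commutes with $*$-pullback in $T$, by proper base change.

It also commutes with $*$-extension in $T$, by the definition of $\coeff^\bI$. So for admissible $\cF$, all specialization maps of the weakly constructible sheaf $\coeff_D(\cF)$ are isomorphisms. This proves (a). \qed

\subsubsection{} We shift $\bL_X$ once and for all so that it is t-exact. This is possible by \eqref{onepoint} and Proposition \ref{microstalk}(b).

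\section{The essential image.}\label{image}

\subsection{Full faithfulness.}

The following is the Plancherel identity of \cite[Section 1.2]{OAI}, which says that the Poincar\'e functor applied to the Whittaker coefficients recovers the object.

\begin{thm}[\cite{OAI}]\label{oai}
At irrational level, the functor $\coeff^{\on{loc}}$ from all twisted D-modules on $\Bun_G$ to $\Whit_{\Ran}$ is fully faithful.
\end{thm}

\begin{pr}\label{ff}
The functor $\bL_X$ is fully faithful.
\end{pr}

\begin{proof}
By t-exactness and completeness it suffices to treat bounded objects $\cF,\cF'$. By Theorem \ref{bog} we may replace $\bL_X$ with $\coeff^{\on{loc}}$. In both the Betti and the de Rham settings,
$$\Hom(\coeff^{\on{loc}}\cF,\coeff^{\on{loc}}\cF')=\lim_\alpha\Hom(\coeff_\alpha\cF,\coeff_\alpha\cF').$$
Here $\alpha$ runs over finite sets of moving points with a bound on the poles, and $\coeff_\alpha$ takes values in the Whittaker category $\Whit_\alpha$ of the corresponding Drinfeld compactification $\cQ_\alpha$ (\cite{G2}). The map $\cQ_\alpha\to\Bun_G$ is proper. For D-modules, direct image along it gives a left adjoint $\Poinc_\alpha$ to $\coeff_\alpha$. Theorem \ref{oai} says that
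\begin{equation}\label{plancherel}
\on{colim}_\alpha\,\Poinc_\alpha\circ\coeff_\alpha\xrightarrow{\ \sim\ }\on{Id}.
\end{equation}

In the Kirillov model, $\Whit_\alpha$ is the image of an idempotent functor $e_\alpha$ on sheaves on $\cQ_\alpha/\bG_m$. The functors $e_\alpha$ and $\coeff_\alpha$ are built from $!$-pullbacks and $*$-averagings, by the same formulas in both settings. So they have regular holonomic kernels. The kernel of $\Poinc_\alpha\circ e_\alpha$ is a direct image of a regular object tensored with $\exp(\psi)$, along a map whose fibers carry a $\bG_m$-action scaling $\psi$. It is regular too, since Fourier transform preserves regularity of monodromic modules (\cite{Br}). All these kernels involve only representable or unipotent direct images. They thus become compact when the target variable is pulled back to an affine scheme (\cite{DG}).

By \S\ref{cutoff} we may work over $U$, where continuous functors between categories of D-modules, and their natural transformations, are the same as kernels and maps of kernels (\cite{DG}, \cite[Section 2]{OAI}). So the adjunction is expressed by maps of regular holonomic kernels, and Riemann--Hilbert carries it to constructible kernels. A constructible kernel $K$ acts on \emph{all} Betti sheaves by
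$$K\star\cF=\on{pr}_{2*}\mathcal{H}om(\mathbb DK,\on{pr}_1^!\cF),$$
compatibly with composition. We obtain, in the Betti setting,
$$\Hom(\coeff_\alpha\cF,\coeff_\alpha\cF')=\Hom(K_\alpha\star\cF,\cF'),$$
where $K_\alpha$ is the kernel of $\Poinc_\alpha\circ\coeff_\alpha$.

Finally, pull back the target variable to an affine chart. Then \eqref{plancherel} is an isomorphism between a colimit of compact regular holonomic objects and another such object. It therefore holds in the ind-completion of the category of such objects. The functor $K\mapsto K\star\cF$ extends continuously to that ind-completion. Hence $\on{colim}K_\alpha\star\cF\cong\cF$, which proves the proposition.
\end{proof}

\subsubsection{} Let $\cC_X\subset\cS^\heartsuit$ be the image of the nilpotent perverse sheaves. It is a full subcategory closed under colimits, and its inclusion has a left adjoint $L$. We now check the hypotheses of Theorem \ref{rigidity}.

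\subsection{Finite generation.}

\begin{lm}\label{fg}
The category $\cC_X$ is the category of modules over a finitely generated algebra.
\end{lm}

\begin{proof}
Write the frame torsor of $\cL|_U$ as a quotient of a smooth variety $Z$ by a connected group. Fix a stratification of $Z$ adapted to the nilpotent cone. Weakly constructible complexes on $Z$ are representations of the exit path $\infty$-category. This $\infty$-category is finite, so they form a DG category of finite type (\cite{TV}).

Take one microstalk on each component of the conormal variety. Their sum is t-exact, conservative, and commutes with limits and colimits. It is thus corepresented by a compact generator with connective endomorphism algebra $\cE$. By \cite{TV} the DG algebra $\cE$ is homotopically finitely presented, so $H^0\cE$ is finitely presented. Perverse sheaves are the $H^0\cE$-modules.

By \S\ref{cutoff}, $\cC_X$ is the full subcategory of these given by twisted equivariance and by nilpotence of the extension to $\Bun_G$. Both conditions are stable under subobjects, quotients and products. Such a subcategory consists of the modules over a quotient of $H^0\cE$.
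\end{proof}

\subsection{Moving the curve.}

\subsubsection{} Choose a family of curves over a smooth connected algebraic curve $S$, with $X$ as a fiber, whose monodromy has finite index in the mapping class group. Such a family exists by the Lefschetz theorem, applied to the moduli space of curves with level structure. A path in $S$ identifies the surfaces $X_s$ along it, and so identifies their categories $\cS$.

\begin{lm}\label{constant}
Let $\cF$ be an admissible family over an analytic path $J\to S$. Then the objects $\bL_{X_\tau}(\cF_\tau)$, for $\tau\in J$, are isomorphic.
\end{lm}

\begin{proof}
Form $\coeff^{\on{loc}}(\cF)$ relative to $J$. Its $!$-restrictions to the strata are the sheaves $\coeff_D(\cF)$ on the relative configuration spaces. By Proposition \ref{microstalk}(a), these are local systems and their formation commutes with restriction to fibers.

In relative local coordinates on the curve, the Beilinson--Drinfeld Grassmannian, its strata, the twisting and the Whittaker character are constant along $J$. So is $\on{FLE}$. Therefore $\on{FLE}(\coeff^{\on{loc}}\cF)$ is a locally constant family of lax sections, with fibers $\Gamma_q\bL_{X_\tau}(\cF_\tau)$. The lemma follows, as $\Gamma_q$ is fully faithful and topological.
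\end{proof}

\begin{pr}\label{family}
There is a subset $S^\circ\subset S$ with countable complement such that:
\begin{enumerate}[(a)]
\item for $s\in S^\circ$, the category $\cC_{X_s}$ is stable under a subgroup of finite index in $\MCG$;
\item if $\cC_{X_s}=\cS^\heartsuit$ for all $s\in S^\circ$, then the same holds for all $s\in S$.
\end{enumerate}
\end{pr}

\begin{proof}
Take a quasi-compact open in the relative $\Bun_G$ and present it as in Lemma \ref{fg}. Choose an invariant Whitney stratification adapted to the nilpotent cone over the generic point of $S$. Away from finitely many points of $S$, the stratified space and its conormal varieties are topologically locally trivial (\cite{Ve}). So a perverse sheaf on a fiber extends uniquely along any path avoiding these points. Its equivariance extends with it, and so does the vanishing of its microstalks outside the nilpotent cone.

Exhaust $\Bun_G$ by countably many opens, and let $S^\circ$ be the complement of all the exceptional points. Along any analytic path in $S^\circ$, a nilpotent perverse sheaf then extends to an admissible family. Every class in $\pi_1(S)$ is represented by a piecewise analytic loop in $S^\circ$. So (a) follows from Lemma \ref{constant}.

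For (b), choose an arc $[0,1)\to S$ starting at the given point $s$, with $(0,1)$ mapping to $S^\circ$. Given $\mathsf N\in\cS^\heartsuit$, choose an admissible family over $(0,1)$ whose fibers map to $\mathsf N$. Its $*$-extension to $[0,1)$ is admissible, because the relative nilpotent cone is closed (\cite[Theorem 6.3.1]{KS}). By Lemma \ref{constant}, its fiber at $0$ maps to $\mathsf N$. That fiber is perverse, since $\bL_{X_s}$ is t-exact and conservative.
\end{proof}

\subsection{Degeneration to the critical level.}

\begin{pr}\label{large}
For $\lambda\neq0$, the image of $\End(P_\lambda)$ in $\End(LP_\lambda)$ has Gelfand--Kirillov dimension at least $d$.
\end{pr}

\begin{proof}
The twisting has monodromy $-v$ along the fibers of $\cL$, where $v=e^{\pi ic/h^\vee}$ is transcendental. So it is defined over the discrete valuation ring $\fo=\overline\bQ[v]_{(v-1)}\subset\bC$, and it is the critical twisting at $v=1$.

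On nilpotent sheaves of $\fo$-modules, $\coeff_{\lambda x}$ commutes with limits and colimits. It is corepresented by a compact object $\cW$. Put $\cE=\End(\cW)$. Its formation commutes with extension of scalars. By \eqref{onepoint} and t-exactness,
$$H^0(\cE)\otimes_\fo\bC=\End(LP_\lambda).$$
Apply Proposition \ref{microstalk}(a) with $x$ moving in $X^\circ$. Each $\gamma\in\pi_1(X^\circ)$ gives a unit $\tilde\gamma\in H^0(\cE)$. Up to a scalar, it is the image of the automorphism of $P_\lambda$ which moves the marked point along $\gamma$.

At $v=1$, the Casselman--Shalika formula (\cite{FGV}) identifies $\coeff_{\lambda x}$ with $\coeff_0$ composed with a Hecke functor, compatibly with moving $x$. The Betti Langlands equivalence (\cite{GLC}) then gives
$$\cE\otimes^L_\fo\overline\bQ\cong\big(\cO(Y)\otimes\End V\big)^{\Gv},$$
where $V$ is the classical representation $V_\lambda$ or its dual. Up to a scalar, $\tilde\gamma$ goes to the function $\rho\mapsto\rho(\gamma)$. The right side is in degree $0$, since $Y$ has the expected dimension. Hence $H^0(\cE)$ is torsion-free over $\fo$. Elements of $H^0(\cE)$ with linearly independent reductions are therefore linearly independent over $\bC$.

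It remains to see that the algebra $\Lambda$ generated by the functions $\rho\mapsto\rho(\gamma)$ has Gelfand--Kirillov dimension $d$. A very general $\rho$ has Zariski dense image. So $\Lambda$ spans the matrix algebra over the function field of $Y$, and is a prime PI algebra. Its dimension is the transcendence degree of the center of its quotient ring (\cite[Chapter 10]{KL}). This center contains the traces $\on{tr}\rho(\gamma)$. They generate a field of transcendence degree $d$, because $Y\git\Gv$ is finite over the $\on{GL}(V)$-character variety (\cite{Vi}).
\end{proof}

\section{The skein category at roots of unity.}\label{roots}

\subsection{Spreading out.}

\subsubsection{} Let $R\subset\bC$ be a finitely generated $\bQ[t^{\pm1}]$-subalgebra, which we enlarge whenever needed. Lusztig's integral forms give algebras $\cA_R$ and $\fF_R$, with an action of the divided power form $U_R$. Filter $\cA_R$ by Peter--Weyl degree, placing $V_\lambda^*\otimes V_\lambda$ in degree $\on{ht}(2\lambda)$. The pieces $F_n\cA_R$ are finite free over $R$ and $U_R$-stable.

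The next lemma refines the Noetherianity theorem of \cite{BFR}, and is proved by the same method.

\begin{lm}\label{free}
After enlarging $R$, the algebras $\cA_R$ and $\fF_R$ are left and right Noetherian. If $\mathsf N$ is a finitely generated module over one of them, with a good filtration, then $\gr\mathsf N$ becomes projective over $R$ after inverting one element.
\end{lm}

\begin{proof}
We treat $\cA$; the case of $\fF$ is the same. Let $\mathsf S=\bigoplus V_\lambda$ with the Cartan product, using dual Weyl lattices. It is generated by the fundamental modules. Let $\mathsf S'$ be the braided tensor product of $4g$ copies of $\mathsf S$, one for each end of a handle. Up to rescaling the Cartan products, $\gr\cA_R$ is the part of $\mathsf S'$ in which the two ends of each handle have dual highest weights. It is a direct summand of $\mathsf S'$ as a bimodule over itself. It thus suffices to show that $\mathsf S'$ is Noetherian and that its finitely generated modules are generically free.

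The algebra $\mathsf S'$ is generated by weight vectors $u$ of the fundamental modules in the $4g$ factors. Write $i(u)$ for the factor and $h(u)$ for the height of the weight. The $R$-matrix is triangular, and each Cartan product is braided commutative up to a scalar. So we have relations
$$uw=(\text{unit})\,wu+\sum(\text{scalar})\,w'u'.$$
Here $u',w'$ lie in the same modules as $u,w$, with $h(u')=h(u)+k$ and $h(w')=h(w)-k$ for some $k>0$. Numbering the factors suitably, such a relation holds whenever $i(u)\leq i(w)$. For $i(u)=i(w)$ we use it only when $h(u)\geq h(w)$.

Give $u$ the degree $C_1+C_2\,i(u)h(u)-h(u)^2$, with $C_1\gg C_2\gg0$, rescaled to be an integer. Each $w'u'$ then has smaller degree than $uw$. This is due to the linear term if $i(u)<i(w)$, and to the quadratic term otherwise. The associated graded algebra is a quotient of a quantum polynomial ring over $R$. Such a ring is Noetherian and satisfies generic freeness (\cite{MR}).
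\end{proof}

\subsubsection{} A \emph{specialization} is a homomorphism $R\to\bC$ sending $t$ to a primitive root of unity $\zeta$ of prime order $\ell$. We denote specialized objects by a subscript $\zeta$. A \emph{general} specialization is one where $\ell$ is large and finitely many prescribed non-zero elements of $R$ stay non-zero. Since $t$ is transcendental, general specializations exist by Chevalley's theorem.

By Lemma \ref{free}, any finite diagram of finitely generated objects of $\cS^\heartsuit$ is defined over some $R$. Under a general specialization, its exact sequences remain exact, and finitely many given non-zero elements remain non-zero.

\subsection{The Frobenius center.}

\subsubsection{}\label{frob} We use the following results of \cite{GJS}, valid for large $\ell$.
\begin{enumerate}
\item Quantum Frobenius gives central subalgebras $\cO(\Gv)\subset\fF_\zeta$ and $\cO(\Gv^{2g})\subset\cA_\zeta$, over which these algebras are finite. The map $\mu_q$ restricts to $\mu^*$.
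\item On a $U_\zeta$-module, $\cO(\Gv)$ acts by evaluation at $1$, and $\fF_\zeta$ acts through a surjection onto the small quantum group $u_\zeta$.
\item The algebra $\cA_\zeta$ is Azumaya over a neighborhood of $Y$.
\end{enumerate}
The inclusion in (1) comes from a ribbon functor $\Rep(\Gv)\to\Rep_\zeta(\Gv)$. So $\MCG$ acts on $\cO(\Gv^{2g})\subset\cA_\zeta$ in the usual way. By (1) and (2), for a finitely generated $\mathsf N\in\cS^\heartsuit$ the module $\mathsf N_\zeta$ is a coherent sheaf on $Y$. Its support is $\Gv$-stable.

Fix a finite set $\Sigma$ of dominant weights in one block. Put
$$V=\bigoplus_{\lambda\in\Sigma}V_\lambda,\qquad P=P_\Sigma=P_V,\qquad B=B_\Sigma=\End(P)^{\on{op}}.$$

\begin{lm}\label{cm}
For a general specialization:
\begin{enumerate}[(a)]
\item $P_\zeta$ is a maximal Cohen--Macaulay sheaf on $Y$;
\item $\Hom_{U_\zeta}(V_\zeta,P_\zeta)$ is spanned by specializations of elements of $B_R=\Hom_{U_R}(V_R,P_R)$.
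\end{enumerate}
\end{lm}

\begin{proof}
The algebra $U_q(\check{\mathfrak g})$ has global dimension at most $\dim G$. It is flat over $\fF$, being finite free over an Ore localization (\cite{JL}). Hence $V$ has projective dimension at most $\dim G$ over $\fF$. By semisimplicity of $\Rep_q(\Gv)$, it has an equivariant resolution of that length by direct summands of modules $\fF\otimes V_i$, with $V_i$ finite-dimensional. We take the first term to be $\fF\otimes V$.

Specialize this resolution and tensor it with $\cA_\zeta$ over $\fF_\zeta$. Call the result $K_\bullet$. By \S\ref{frob} its homology is supported on $Y$, and its terms are vector bundles near $Y$. Its length is at most $\dim G$, which is the codimension of $Y$. By the acyclicity lemma, $K_\bullet$ is a resolution of $P_\zeta$, and (a) holds.

For $\ell$ large, $V_\zeta$ and the $V_{i,\zeta}$ are tilting. The module $\cA_\zeta$ is filtered by tensor products of dual Weyl modules. By \cite{Par}, each $V_\zeta^*\otimes K_j$ therefore has a filtration by dual Weyl modules, and so has no higher $U_\zeta$-cohomology. As $K_\bullet$ is finite, the same vanishing holds for its syzygies. So
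$$\Hom_{U_\zeta}(V_\zeta,\cA_\zeta\otimes V_\zeta)\to\Hom_{U_\zeta}(V_\zeta,P_\zeta)$$
is surjective. The filtration of $V^*\otimes\cA\otimes V$ by dual Weyl modules is defined over $R$, so the left side is spanned by specializations. This gives (b).
\end{proof}

\begin{pr}\label{prime}
The algebra $B$ is left and right Noetherian, and prime. If $\mathfrak a\subset B$ is a non-zero two-sided ideal, then $B/\mathfrak a$ has Gelfand--Kirillov dimension at most $d-1$.
\end{pr}

\begin{proof}
The object $P$ is the largest quotient of $\cA\otimes V$ lying in $\cS^\heartsuit$. So $B$ is a quotient of the algebra of equivariant endomorphisms of $\cA\otimes V$. The latter module is projective among equivariant modules and Noetherian, and so is its $\cA$-dual. Hence that algebra is Noetherian on both sides.

Let $E=\End_{\cA_\zeta}(P_\zeta)$. By \S\ref{frob}(2), $u_\zeta$ acts trivially on $E$. So $E$ is a $\Gv$-equivariant sheaf of algebras on $Y$, with $E^{\Gv}=\Hom_{U_\zeta}(V_\zeta,P_\zeta)$. It is torsion-free by Lemma \ref{cm}(a), and generically central simple by \S\ref{frob}(3). Its weights lie in the root lattice, so the center of $\Gv$ acts trivially. By descent, $E^{\Gv}$ generates $E$ over $Y^{\on{good}}$. It follows that every non-zero ideal of $E^{\Gv}$ spans the generic fiber of $E$. In particular $E^{\Gv}$ is prime.

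Given non-zero $a,a'\in B$, choose a specialization where both stay non-zero. Then $a_\zeta E^{\Gv}a'_\zeta\neq0$, so $aBa'\neq0$ by Lemma \ref{cm}(b). Thus $B$ is prime.

Now let $\mathsf N=P/P\mathfrak a$. As $P$ is projective, $B/\mathfrak a=\Hom_{U_q}(V,\mathsf N)$. By Lemma \ref{cm}(b), $\mathfrak a$ specializes to a non-zero ideal of $E^{\Gv}$. So $\mathsf N_\zeta$ is supported on a proper closed $\Gv$-stable subset $Z\subset Y$, and $\dim Z\git\Gv\leq d-1$.

Let $F_n\mathsf N$ be the image of $F_n\cA\otimes V$. Words of length $n$ in finitely many elements of $B/\mathfrak a$ lie in $\Hom_{U_q}(V,F_{Cn}\mathsf N)$, for a constant $C$. By Lemma \ref{free}, for a general specialization all $(F_n\mathsf N)_\zeta$ embed in $\mathsf N_\zeta$. Semicontinuity gives
$$\dim\Hom_{U_q}(V,F_n\mathsf N)\leq\dim\Hom_{U_\zeta}(V_\zeta,(F_n\mathsf N)_\zeta).$$
Let $\Phi$ be an equivariant good filtration of $\mathsf N_\zeta$ as an $\cO(Y)$-module. Each generator of $\cA_\zeta$ acts $\cO(Y)$-linearly, and so raises $\Phi$ by a bounded amount. Hence $(F_n\mathsf N)_\zeta\subset\Phi_{C'n+C'}$ for a constant $C'$.

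The space $\Hom_{u_\zeta}(V_\zeta,\mathsf N_\zeta)$ is an equivariant coherent sheaf supported on $Z$, on which $\Phi$ induces a good filtration. Its $\Gv$-invariants form a coherent sheaf supported on $Z\git\Gv$, again with a good filtration. So the right side of the inequality is $O(n^{d-1})$.
\end{proof}

\subsection{Invariant divisors.}

\begin{pr}\label{nodivisor}
No non-empty $\Gv$-stable divisor in $Y$ is stable under a subgroup of finite index in $\MCG$.
\end{pr}

\begin{proof}
Let $Z$ be such a divisor. Replacing it by the union of its translates, we may assume that it is $\MCG$-stable. By \S\ref{charvar} it comes from a divisor $Z_M$ in $M$. We first show that a multiple of $Z_M$ is principal.

By non-abelian Hodge theory, $M$ is homeomorphic to the moduli space of regularly stable $\Gv$-Higgs bundles. That space contains the cotangent bundle of the space of regularly stable bundles, with complement of codimension at least two. The regularly stable locus also has complement of codimension at least two in $\Bun_{\Gv}$ (\cite[Theorem II.6]{Fal}). So $M$ and $\Bun_{\Gv}$ have the same rational cohomology in degrees at most two.

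By \cite{AB}, $H^1(M,\bQ)=0$, and $H^2(M,\bQ)$ is spanned by the integral over $X$ of the degree four characteristic class. On the character variety this class has Hodge type $(2,2)$ (\cite{Sh}). The class of $Z_M$ has type $(1,1)$, and so it vanishes. A smooth compactification of $M$ has $\on{Pic}^0=0$, and on it the class of the closure of $Z_M$ is a rational combination of boundary classes. Hence a multiple of $Z_M$ is the divisor of a function $f$. By normality, $f$ extends to $Y$.

The units on $M$ are constant, as $H^1(M,\bQ)=0$. So $\MCG$ rescales $f$. Let $K\subset\Gv$ be a compact form. The compact set $Y_K=\Hom(\pi_1(X),K)$ is $\MCG$-stable and Zariski dense in $Y$. Comparing maxima on $Y_K$, we see that the scalars have absolute value one. So $|f|$ is an invariant function on $Y_K/K$. By ergodicity (\cite{PX}), it is almost everywhere equal to a constant, which is non-zero.

Let $\sigma$ be the real structure on $Y$ defined by $K$. Then the regular function $f\cdot\overline{f\circ\sigma}$ is a non-zero constant. Thus $f$ is a unit and $Z$ is empty.
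\end{proof}

\section{Essential surjectivity.}\label{end}

\subsection{Proof of Theorem \ref{rigidity}.}

The category $\cC$ is closed under direct summands, so we may work in one block. Its inclusion is exact, so the objects $LP_\lambda$ are compact projective generators of $\cC$. Put $A_\Sigma=\End(LP_\Sigma)^{\on{op}}$.

For $\Sigma$ large, hypothesis (i) shows that $LP_\Sigma$ alone generates the block of $\cC$. Then $A_\Sigma$ is finitely generated, because finite generation is Morita invariant (\cite{MS}). We consider only such $\Sigma$, and we assume that $\Sigma$ contains a non-zero weight.

\subsubsection{The unit is injective.} By (iii) and Proposition \ref{prime}, the map $B_\Sigma\to A_\Sigma$ is injective. As this holds for all large $\Sigma$, the unit $P_\Sigma\to LP_\Sigma$ is injective.

\subsubsection{The generic object lies in $\cC$.} Let $Q_\Sigma$ be the Goldie quotient ring of $B_\Sigma$. It is simple Artinian, and flat over $B_\Sigma$ on both sides. For $\Sigma\subset\Sigma'$, with corresponding idempotent $e$, one has $Q_\Sigma=eQ_{\Sigma'}e$ and $B_{\Sigma'}e\otimes_{B_\Sigma}Q_\Sigma=Q_{\Sigma'}e$ (\cite[Chapter 3]{MR}). So the rings $Q_\Sigma$ form a category $\mathbf Q$ with objects $\lambda$. Its modules form a semisimple category, and the induction functor from our block to $\mathbf Q$-modules is exact. The object
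$$I=P_\Sigma\otimes_{B_\Sigma}Q_\Sigma$$
is the restriction of a $\mathbf Q$-module. It is therefore injective in $\cS^\heartsuit$. It contains $P_\Sigma$, and $\End(I)^{\on{op}}=\Hom(P_\Sigma,I)=Q_\Sigma$.

We now drop the subscript $\Sigma$. By flatness, $I$ embeds in $LP\otimes_BQ$. The latter lies in $\cC$, since $\cC$ is closed under colimits. The embedding splits because $I$ is injective. Hence $I\in\cC$.

The inclusion $P\subset I$ thus extends uniquely to a map $u:LP\to I$. For each $a\in A$ there is a unique endomorphism $r(a)$ of $I$ with $u\circ a=r(a)\circ u$. This defines a homomorphism $r:A\to Q$ extending $B\subset Q$. Its image $A'$ is finitely generated. Let $\Gamma\subset\MCG$ be the subgroup given by (ii). All the constructions are canonical, so $A'$ is $\Gamma$-stable.

\subsubsection{Poles.} For $a\in Q$, put
$$\mathsf N(a)=(P+Pa)/P\subset I/P,\qquad Z(a)=\on{supp}\mathsf N(a)_\zeta\subset Y.$$
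We claim that for a general specialization $Z(a)$ has pure codimension one, and that it is empty only if $a\in B$.

Write $a=bs^{-1}$ with $b,s\in B$ and $s$ regular. Right multiplication by $s$ identifies $\mathsf N(a)$ with $(Ps+Pb)/Ps\subset P/Ps$. Under a general specialization, $s$ remains injective on $P_\zeta$ and $\mathsf N(a)_\zeta$ embeds in $P_\zeta/P_\zeta s$. By Lemma \ref{cm}(a), all associated primes of this cokernel have height one. The same is then true of its subsheaf $\mathsf N(a)_\zeta$. If $Z(a)$ is empty, then $\mathsf N(a)=0$ by Lemma \ref{free}, which means that $a\in B$. This proves the claim.

\subsubsection{There are no poles.} Let $a_1,\dots,a_k$ generate $A'$, and put $Z=\bigcup Z(a_i)$. Let $P^{(n)}\subset I$ be the sum of the submodules $Pw$, over words $w$ of length at most $n$ in the $a_i$. For $w$ of length $n$, right multiplication by $w$ gives a surjection
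$$\mathsf N(a_i)\to(P^{(n)}+Pa_iw)/P^{(n)}.$$
So $P^{(n)}/P$ has a finite filtration by quotients of the modules $\mathsf N(a_i)$. For every $a\in A'$, the module $\mathsf N(a)$ lies in some $P^{(n)}/P$. Hence $Z(a)\subset Z$ for a general specialization.

The group $\Gamma$ is finitely generated. Choose one specialization which is general for the $a_i$ and for their images under a finite symmetric generating set of $\Gamma$. For each such generator $\phi$ we get
$$\phi(Z(a_i))=Z(\phi(a_i))\subset Z.$$
Thus $Z$ is a $\Gv$-stable and $\Gamma$-stable divisor. It is empty by Proposition \ref{nodivisor}. So every $a_i$ lies in $B$, that is, $A'=B$.

\subsubsection{} Fix $\lambda$, and let $u_\lambda:LP_\lambda\to I_\lambda$ be the summand of $u$ corresponding to $\lambda$. It does not depend on $\Sigma\ni\lambda$. For any $\nu$ in the block, apply the equality $A'=B$ with $\Sigma$ containing $\lambda$ and $\nu$. It shows that $u_\lambda$ carries $\Hom(P_\nu,LP_\lambda)$ into $\Hom(P_\nu,P_\lambda)$.

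Since the $P_\nu$ generate, $u_\lambda$ factors through $P_\lambda\subset I_\lambda$. So $P_\lambda$ is a retract of $LP_\lambda$, and lies in $\cC$. As $\cC$ is closed under colimits, $\cC=\cS^\heartsuit$. \qed

\subsection{Proof of the main theorem.}

\begin{proof}[Proof of Theorem \ref{main}]
For $s\in S^\circ$, the category $\cC_{X_s}$ satisfies (i), (ii) and (iii), by Lemma \ref{fg}, Proposition \ref{family}(a) and Proposition \ref{large}. By Theorem \ref{rigidity} it equals $\cS^\heartsuit$. By Proposition \ref{family}(b), we get $\cC_X=\cS^\heartsuit$.

The functor $\bL_X$ is fully faithful by Proposition \ref{ff}, and it commutes with limits and colimits. Its essential image contains the heart, hence all bounded objects. Since $\cS$ is left and right complete, the image is all of $\cS$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corintro}]
Part (a) holds for $\cS$ by definition. Part (b) is \eqref{onepoint} for $\lambda=0$. For (c), in each block take $B_\Sigma=A_\Sigma$ with $\Sigma$ large. This algebra is finitely generated, and it is Noetherian by Proposition \ref{prime}.
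\end{proof}

\end{document}
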